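\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}

\title{Length multiplicities of cusped hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

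\begin{document}

\begin{abstract}
We study how many closed geodesics on a hyperbolic surface with a cusp can have the same length. We prove that this number grows faster than any polynomial on every such surface, and that it grows exponentially outside a totally disconnected subset of Teichm\"uller space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We consider the growth of multiplicities in the length spectrum of a hyperbolic surface $X$. Let $M_X(L)$ be the largest number of primitive closed geodesics sharing a length at most $L$. Randol~\cite{Ran80} deduced from the trace identities of Horowitz~\cite{Hor72} that $M_X(L)$ is always unbounded. This method gives a lower bound which is a power of $L$, see~\cite[Section 3.7]{Bus92}. On arithmetic surfaces, $M_X(L)$ grows exponentially. The gap between these rates leaves two questions. Is the growth polynomial on a typical surface? Are the surfaces with exponential growth nowhere dense in Teichm\"uller space? We will show that for surfaces with a cusp the answer to both is no.

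\begin{thm}[Theorem~\ref{theo:main}]
Every finite-area hyperbolic surface $X$ with a cusp satisfies
\[
M_X(L)\ge \exp\left(\Big(\frac{\log 2}{2}+o(1)\Big)\frac{L}{\log L}\right).
\]
Moreover, every non-constant path in the Teichm\"uller space of $X$ passes through a surface on which the multiplicities grow exponentially.
\end{thm}

Exponential multiplicities are usually associated with arithmetic. An arithmetic group has far fewer traces than conjugacy classes, so even its mean multiplicities grow exponentially~\cite{LS94,BGGS97}. Bogomolny and Schmit~\cite{BS04} found the same behavior in some non-arithmetic triangle groups, and it has since been proved for certain semi-arithmetic surfaces~\cite{BCDT25,Pre26}. All these surfaces have algebraic traces, so they form a countable set. Our result concerns the maximal multiplicity rather than the mean. It gives exponential growth on a dense union of hypersurfaces, which includes surfaces with transcendental traces. The statement about paths is analogous to a theorem of McShane and Parlier~\cite{MP08}, where the conclusion is that two simple closed geodesics have the same length.

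Our geodesics come from subgroups generated by two parabolic elements $P$ and $Q$ at the ends of an arc. If the arc has lambda length $a$, then $P^pQ^q$ has trace $2+a^2pq$. This identity is classical. Traces in such subgroups are used to characterize arithmetic groups in~\cite{Sch96,GL08}, and the variant $a^2pq-2$ is the growth coefficient of the friezes of affine type $D$ in~\cite{BBGTY24}.

The two lower bounds use this subgroup in different ways. For arbitrary $a$, the trace above depends only on the product $pq$, so the divisor function bounds the multiplicity from below. When $a^2$ is rational, replacing $Q$ by a power makes all traces in the subgroup integers. The subgroup may then be very sparse. However, it still has more than $T^{1+\varepsilon}$ elements of norm at most $T$, as in Beardon's theorem on exponents of convergence~\cite{Bea68}, and the pigeonhole principle applies. This use of the pigeonhole principle for subgroups of infinite covolume also appears in~\cite{JN10}. We give direct proofs of the estimates we need.

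Finally, we show that a surface cannot be deformed without $a^2$ becoming rational for some arc. All our arguments are elementary. They need a cusp, and we do not answer the two questions for closed surfaces.

\section{Cusped surfaces and their length spectra}

\subsection{Multiplicities}

In this article, a \emph{cusped surface} is a non-compact quotient $X=\Gamma\backslash\HH$ of finite area, where $\HH$ is the upper half plane and $\Gamma\subset\PSL_2(\RR)$ is discrete and torsion-free. We write elements of $\Gamma$ as matrices in $\SL_2(\RR)$.

The translation length $\ell$ of a hyperbolic element $g\in\Gamma$ satisfies
\begin{equation}\label{eq:length}
|\tr g|=2\cosh(\ell/2),\qquad\text{and hence}\qquad \ell\le 2\log|\tr g|.
\end{equation}
The axis of $g$ projects to a primitive closed geodesic of length $\ell/j$, for some integer $j\ge1$. Only finitely many closed geodesics have length below a given bound. We write $\sys(X)>0$ for the smallest length.

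\begin{definition}
The \emph{multiplicity} $m_X(\ell)$ is the number of unoriented primitive closed geodesics of length $\ell$ on $X$. We set
\[
M_X(L)=\max_{\ell\le L} m_X(\ell).
\]
We say that $X$ has \emph{exponential multiplicities} if there is $\eta>0$ such that $M_X(L)\ge e^{\eta L}$ for all sufficiently large $L$.
\end{definition}

\subsection{Lambda lengths}

We fix a cusp of $X$. After conjugating $\Gamma$, we may assume that it is represented by $\infty$ and that the stabilizer of $\infty$ in $\Gamma$ is generated by
\[
P=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]

\begin{definition}
For $g\in\Gamma$, let $\lambda(g)$ be the absolute value of the lower left entry of $g$. Equivalently,
\begin{equation}\label{eq:lambda}
\lambda(g)=|\tr(Pg)-\tr g|.
\end{equation}
\end{definition}

We have $\lambda(g)>0$ exactly when $g\notin\langle P\rangle$, and in particular for every hyperbolic $g$. In that case, $\lambda(g)$ is the lambda length~\cite{Pen87} of the arc from $\infty$ to $g(\infty)$, taken with respect to the horocycle of length one. Formula~\eqref{eq:lambda} remains valid in every conjugate of $\Gamma$, provided that the parabolic generator is represented by a matrix of trace $2$.

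\begin{lemma}\label{lm:square}
For every $g\in\Gamma$, we have $\lambda(g^2)=|\tr g|\,\lambda(g)$.
\end{lemma}

\begin{proof}
Compare the lower left entries in the Cayley--Hamilton identity $g^2=(\tr g)g-I$.
\end{proof}

\begin{definition}
We say that $X$ has a \emph{rational arc} if $\lambda(g)^2$ is a non-zero rational number for some $g\in\Gamma$.
\end{definition}

\begin{example}\label{ex:torus}
Let $X$ be a once-punctured torus, and let $x,y$ be free generators of $\Gamma$. The commutator $xyx^{-1}y^{-1}$ generates the stabilizer of a cusp and has trace $-2$. Using $-xyx^{-1}y^{-1}$ as the parabolic generator in~\eqref{eq:lambda}, we get
\[
\lambda(x^{-1})=|-\tr(yx^{-1}y^{-1})-\tr(x^{-1})|=2|\tr x|.
\]
So $X$ has a rational arc as soon as $(\tr x)^2$ is rational. This condition places no restriction on the twist parameter along $x$.
\end{example}

\subsection{Teichm\"uller space}\label{sec:teich}

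Let $\TT$ be the Teichm\"uller space of cusped surfaces of genus $h$ with $r\ge1$ cusps, and fix one of the cusps. We use the following classical facts, see for example~\cite[Chapter 10]{FM12}.
\begin{enumerate}[(i)]
\item The space $\TT$ is homeomorphic to $\RR^{6h-6+2r}$. Its dimension is at least $2$, except for the thrice-punctured sphere.
\item A point of $\TT$ is determined by the lengths of a fixed finite list of closed curves.
\item Holonomy representations can locally be chosen to depend real-analytically on the point of $\TT$.
\end{enumerate}
By (iii) and~\eqref{eq:lambda}, each element $g$ of the fundamental group defines a real-analytic function $X\mapsto\lambda_X(g)^2$ on $\TT$.

\section{Words in two parabolic elements}

In this section, we associate a family of hyperbolic elements to an arc. We then show that equal traces in this family give large multiplicities on the surface.

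\subsection{From an arc to a pair of parabolic elements}

\begin{lemma}\label{lm:pair}
Let $g\in\Gamma\setminus\langle P\rangle$. After conjugation by a real translation, $\Gamma$ contains $P$ and all the matrices
\[
\begin{pmatrix}1&0\\ j\lambda(g)^2&1\end{pmatrix},\qquad j\in\mathbb Z.
\]
Furthermore, $\lambda(g)^2\ge4$.
\end{lemma}

\begin{proof}
Conjugation by a translation changes neither $P$ nor $\lambda(g)$. So we may assume that $g(\infty)=0$. Then, with $|c|=\lambda(g)$, we have
\[
g=\begin{pmatrix}0&-1/c\\ c&d\end{pmatrix}
\qquad\text{and}\qquad
gP^{-j}g^{-1}=\begin{pmatrix}1&0\\ jc^2&1\end{pmatrix}.
\]
The element $PgPg^{-1}$ has trace $2-c^2$. Since $\Gamma$ has no elliptic elements and $c\ne0$, we get $c^2\ge4$.
\end{proof}

\begin{notation}\label{not:words}
We fix $g$ as in Lemma~\ref{lm:pair} and a positive integer multiple $s$ of $\lambda(g)^2$. Thus $s\ge4$, and we may assume that $\Gamma$ contains
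\[
Q=\begin{pmatrix}1&0\\ s&1\end{pmatrix}.
\]
A \emph{block} is an expression $P^pQ^q$ with integers $p,q\ge1$. Its matrix is
\begin{equation}\label{eq:block}
P^pQ^q=\begin{pmatrix}1+pqs&p\\ qs&1\end{pmatrix}.
\end{equation}
A \emph{word} is a non-empty product of blocks.
\end{notation}

\begin{lemma}\label{lm:words}
\begin{enumerate}[(a)]
\item Different words give different elements of $\Gamma$.
\item Every word has trace at least $6$, and its axis meets the compact set
\[
K=\{z\in\HH : |z|=\tfrac12,\ |\operatorname{Re}z|\le\tfrac13\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map $P$ sends $(0,\infty)$ onto $(1,\infty)$, and $Q$ sends $(0,\infty)$ onto $(0,1/s)$. Given two different words, cancel their longest common prefix in the letters $P,Q$. If both remainders are non-empty, they start with different letters, so they send $(0,\infty)$ to disjoint sets. If one remainder is empty, the other sends $(0,\infty)$ onto a proper subset. In both cases the two elements are different.

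(b) Let $w$ be a word. Each matrix~\eqref{eq:block} has positive entries and is entrywise at least the identity matrix. Hence $w$ has positive entries and $\tr w\ge2+s\ge6$.

Since $w$ starts with $P$, it maps $[0,\infty]$ into $[1,\infty]$. So it has a fixed point $x_+\ge1$, which is finite because the lower left entry of $w$ is non-zero. Both $P^{-1}$ and $Q^{-1}$ map $[-\infty,0]$ into itself, and $w^{-1}$ starts with $Q^{-1}$. So $w^{-1}$ maps $[-\infty,0]$ into $[-1/s,0]$, and the other fixed point of $w$ is some $x_-\in[-\frac14,0]$.

The axis of $w$ is the semicircle with endpoints $x_-$ and $x_+$. It crosses the circle $|z|=\frac12$ at a point with real part
\[
\xi=\frac{\frac14+x_-x_+}{x_-+x_+}.
\]
The denominator is at least $\frac34x_+\ge\frac34$, and the numerator lies between $-\frac14x_+$ and $\frac14$. Therefore $|\xi|\le\frac13$.
\end{proof}

\subsection{From words to closed geodesics}

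Two words may be conjugate in $\Gamma$, and a word may be a proper power in $\Gamma$. We now check that this costs only a polynomial factor.

\begin{lemma}\label{lm:lifts}
There is a constant $C_0$ such that every primitive closed geodesic of length $\ell_0$ has at most $C_0(\ell_0+1)$ lifts to $\HH$ which meet $K$.
\end{lemma}

\begin{proof}
Let $K_1$ be the closed hyperbolic $1$-neighborhood of $K$. Let $C_0$ be the number of $f\in\Gamma$ with $fK_1\cap K_1\ne\emptyset$, which is finite because $\Gamma$ is discrete. For any $z\in\HH$, at most $C_0$ elements of $\Gamma$ send $z$ into $K_1$.

Fix a lift $\widetilde\gamma$ of the geodesic. Choose points $z_1,\dots,z_k$ on $\widetilde\gamma$, with $k\le\ell_0+1$, whose translates under the stabilizer of $\widetilde\gamma$ come within distance $1$ of every point of $\widetilde\gamma$. A lift meeting $K$ can then be written as $f\widetilde\gamma$, where $f\in\Gamma$ and $fz_i\in K_1$ for some $i$. There are at most $C_0k$ such elements $f$.
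\end{proof}

\begin{proposition}\label{prop:transfer}
There is a constant $C$, depending only on the data in Notation~\ref{not:words}, with the following property. If $n$ different words have the same trace $t\le e^{L/2}$, then
\[
M_X(L)\ge\frac{n}{CL^2}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lm:words} and~\eqref{eq:length}, the words give $n$ different hyperbolic elements with the same translation length $\ell\le L$. Also $L>1$, since $t\ge6$. At most two of these elements share an axis, and all their axes meet $K$.

Each axis is a lift of a primitive closed geodesic of length $\ell/j$, with $1\le j\le L/\sys(X)$. For each $j$ there are at most $M_X(L)$ such geodesics. Lemma~\ref{lm:lifts} now gives
\[
n\le 2\cdot\frac{L}{\sys(X)}\cdot M_X(L)\cdot C_0(L+1).
\]
So we can take $C=4C_0/\sys(X)$.
\end{proof}

\section{Words with the same trace}

By Proposition~\ref{prop:transfer}, it remains to find many words with a common trace. We do this first for arbitrary $s$ (Section~\ref{sec:any}), and then for $s$ an integer (Section~\ref{sec:rational}).

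\subsection{Arbitrary arcs}\label{sec:any}

\begin{proposition}\label{prop:any}
Every cusped surface $X$ satisfies
\[
\liminf_{L\to\infty}\ \frac{\log M_X(L)}{L/\log L}\ \ge\ \frac{\log2}{2}.
\]
\end{proposition}

\begin{proof}
Fix any $s$ as in Notation~\ref{not:words}, and let $N_k$ be the product of the first $k$ primes. There are $2^k$ blocks $P^pQ^q$ with $pq=N_k$. By~\eqref{eq:block}, they all have trace $2+sN_k$.

For large $L$, let $k$ be maximal with $2+sN_k\le e^{L/2}$. The prime number theorem gives $\log N_k\sim\log N_{k+1}\sim k\log k$. Hence $k\log k\sim L/2$, that is, $k\sim L/(2\log L)$. Proposition~\ref{prop:transfer} gives $M_X(L)\ge2^k/(CL^2)$, and the claim follows.
\end{proof}

\begin{remark}\label{rem:bounded}
If $s$ is transcendental, the order $L/\log L$ cannot be improved using words with a fixed number $k$ of blocks. Indeed, by~\eqref{eq:block}, the trace of $P^{p_1}Q^{q_1}\cdots P^{p_k}Q^{q_k}$ is a polynomial in $s$ of degree $k$ with non-negative integer coefficients. Its leading coefficient is $N=\prod_i p_iq_i$. So the trace determines $N$, and it is shared by at most $\tau(N)^{2k}$ words, where $\tau$ is the divisor function. By Wigert's bound $\log\tau(N)=O(\log N/\log\log N)$, this number is $\exp(O_k(L/\log L))$ for traces at most $e^{L/2}$.
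\end{remark}

\subsection{Rational arcs}\label{sec:rational}

In this subsection, we assume that $\lambda(g)^2=A/B$ with positive integers $A$ and $B$. We take $s=B\lambda(g)^2=A$ in Notation~\ref{not:words}. Then $A\ge4$, and every word has an integer trace. In particular, words with different numbers of blocks can have the same trace.

\begin{example}
Consider any once-punctured torus with $\tr x=3$, as in Example~\ref{ex:torus}. We can take $s=36$. From~\eqref{eq:block}, we compute
\[
\tr(P^pQ^qP^{p'}Q^{q'})=2+(p+p')(q+q')s+pp'qq's^2.
\]
So $PQPQ^2$ has trace $2+6s+2s^2=2+78s$. This is also the trace of the eight blocks $P^pQ^q$ with $pq=78$.
\end{example}

\begin{notation}
We set
\[
b=1+\sqrt A\ge3\qquad\text{and}\qquad\sigma=1+\frac1{2b}.
\]
The \emph{weight} of the block $P^pQ^q$ is $b^2pq$. The weight of a word is the product of the weights of its blocks.
\end{notation}

\begin{lemma}\label{lm:weight}
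The trace of a word is at most twice its weight.
\end{lemma}

\begin{proof}
Conjugation by $\operatorname{diag}(A^{1/4},A^{-1/4})$ turns $P^p$ and $Q^q$ into
\[
\begin{pmatrix}1&p\sqrt A\\0&1\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}1&0\\ q\sqrt A&1\end{pmatrix}.
\]
Their Euclidean operator norms are at most $1+p\sqrt A\le bp$ and $1+q\sqrt A\le bq$, respectively. The operator norm is submultiplicative, and the trace of a $2\times2$ matrix is at most twice its norm.
\end{proof}

The next lemma is an explicit form of Beardon's inequality for our words. The point is that $\sigma>1$, however large $A$ is.

\begin{lemma}\label{lm:count}
There is a constant $W$ such that, for every $T\ge1$, at least $(T/W)^\sigma-1$ words have weight at most $T$.
\end{lemma}

\begin{proof}
We have
\[
\sum_{p\ge1}p^{-\sigma}>\frac1{\sigma-1}=2b
\qquad\text{and}\qquad
b^\sigma=b\cdot b^{1/(2b)}\le b\,e^{1/(2e)}<2b.
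\]
So there is an integer $R$ with $\sum_{p=1}^R(bp)^{-\sigma}\ge1$. Let $\mathcal B$ be the set of blocks $P^pQ^q$ with $p,q\le R$, and write $|\beta|$ for the weight of $\beta\in\mathcal B$. With $W=b^2R^2$, we have
\begin{equation}\label{eq:kraft}
9\le|\beta|\le W\quad\text{for all }\beta\in\mathcal B,
\qquad\text{and}\qquad
\sum_{\beta\in\mathcal B}|\beta|^{-\sigma}\ge1.
\end{equation}

Let $n(T)$ be the number of finite sequences of blocks in $\mathcal B$ with weight at most $T$. Here we include the empty sequence, which has weight $1$. It suffices to show that $n(T)\ge(T/W)^\sigma$ for $1\le T\le9^jW$, and we do so by induction on $j\ge0$.

For $1\le T\le W$, the empty sequence gives $n(T)\ge1\ge(T/W)^\sigma$. Now let $W<T\le9^{j+1}W$. Then $1<T/|\beta|\le9^jW$ for every $\beta\in\mathcal B$. Sorting the non-empty sequences by their first block and using~\eqref{eq:kraft}, we get
\[
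n(T)\ge\sum_{\beta\in\mathcal B}n\big(T/|\beta|\big)
\ge\Big(\frac TW\Big)^\sigma\sum_{\beta\in\mathcal B}|\beta|^{-\sigma}
\ge\Big(\frac TW\Big)^\sigma.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:rational}
Suppose that $\lambda(g)^2=A/B$ for some $g\in\Gamma$ and positive integers $A,B$. Then, for all sufficiently large $L$,
\[
M_X(L)\ge\exp\Big(\frac{L}{8\sqrt A}\Big).
\]
\end{proposition}

\begin{proof}
Set $T=\frac12e^{L/2}$. By Lemma~\ref{lm:weight}, the trace of a word of weight at most $T$ is a positive integer at most $2T$. By Lemma~\ref{lm:count}, one of these integers is the trace of at least
\[
\frac{(T/W)^\sigma-1}{2T}
\]
words. For large $L$, this number is at least $c\,e^{(\sigma-1)L/2}=c\,e^{L/(4b)}$, with $c>0$ independent of $L$. Proposition~\ref{prop:transfer} gives
\[
M_X(L)\ge\frac{c\,e^{L/(4b)}}{CL^2}.
\]
Since $\sqrt A\ge2$, we have $4b\le6\sqrt A<8\sqrt A$, and the result follows.
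\end{proof}

\begin{corollary}\label{cor:Q}
If $(\tr f)^2$ is rational for every $f\in\Gamma$, then $X$ has exponential multiplicities.
\end{corollary}

\begin{proof}
Take any $g\notin\langle P\rangle$, and let $s=\lambda(g)^2$ in Notation~\ref{not:words}. Then
\[
8s=(2+s)^2-(2-s)^2=\big(\tr(PQ)\big)^2-\big(\tr(PQ^{-1})\big)^2
\]
is rational. So Proposition~\ref{prop:rational} applies.
\end{proof}

Corollary~\ref{cor:Q} does not require the traces to be algebraic integers. For example, it applies to the non-arithmetic pseudomodular surfaces of Long and Reid~\cite{LR02}, after passing to torsion-free subgroups of finite index.

\section{Exponential multiplicities occur in every deformation}

\subsection{Surfaces with a rational arc}

Let $\DD\subset\TT$ be the set of surfaces with a rational arc at the fixed cusp. It is a countable union of level sets of the real-analytic functions $X\mapsto\lambda_X(g)^2$.

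\begin{proposition}\label{prop:connected}
Every connected subset of $\TT$ with more than one point meets $\DD$.
\end{proposition}

\begin{proof}
Let $Z\subset\TT\setminus\DD$ be connected and non-empty. Let $g$ be an element of the fundamental group which is neither trivial nor peripheral, so that $g$ and $g^2$ are hyperbolic on every surface in $\TT$. The functions $\lambda_X(g)^2$ and $\lambda_X(g^2)^2$ are positive and continuous, and they take no rational value on $Z$. So both are constant on $Z$. By Lemma~\ref{lm:square},
\[
|\tr g|=\frac{\lambda_X(g^2)}{\lambda_X(g)}
\]
is constant on $Z$ as well. Hence every closed geodesic has constant length on $Z$. By Section~\ref{sec:teich}(ii), $Z$ is a single point.
\end{proof}

\begin{corollary}\label{cor:dense}
If $\dim\TT>0$, then $\DD$ is dense in $\TT$ and contains uncountably many surfaces with a transcendental trace.
\end{corollary}

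\begin{proof}
By Proposition~\ref{prop:connected}, $\DD$ meets every open ball. The complement of a countable subset of $\RR^d$ is connected and infinite for $d\ge2$, so $\DD$ is uncountable. By Section~\ref{sec:teich}(ii), only countably many points of $\TT$ have all their traces algebraic.
\end{proof}

\subsection{Main result}

We can now put the pieces together.

\begin{theorem}\label{theo:main}
Let $\TT$ be a Teichm\"uller space of finite-area hyperbolic surfaces with at least one cusp.
\begin{enumerate}[(1)]
\item Every $X\in\TT$ satisfies
\[
M_X(L)\ge\exp\left(\Big(\frac{\log2}{2}+o(1)\Big)\frac{L}{\log L}\right)\qquad\text{as }L\to\infty.
\]
In particular, $M_X(L)$ grows faster than any polynomial.
\item The set of surfaces in $\TT$ which do not have exponential multiplicities is totally disconnected. In particular, every non-constant path in $\TT$ contains a surface with exponential multiplicities.
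\item If $\dim\TT>0$, the surfaces with exponential multiplicities are dense in $\TT$, and uncountably many of them have a transcendental trace.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Proposition~\ref{prop:any}. By Proposition~\ref{prop:rational}, every surface in $\DD$ has exponential multiplicities. So part (2) follows from Proposition~\ref{prop:connected}, and part (3) follows from Corollary~\ref{cor:dense}.
\end{proof}

Dolgopyat and Jakobson~\cite{DJ16} used a Baire category argument to show that the length spectrum of a topologically generic surface has arbitrarily small gaps. The same kind of argument, combined with Theorem~\ref{theo:main}, gives arbitrarily narrow clusters of almost exponential size.

\begin{corollary}
Let $\psi$ and $\omega$ be positive functions on $(0,\infty)$, with $\omega(L)\to\infty$ as $L\to\infty$. There is a dense $G_\delta$ set of surfaces $X\in\TT$ with the following property. For arbitrarily large $L$, there are at least $e^{L/\omega(L)}$ primitive closed geodesics on $X$ whose lengths are less than $L$ and differ pairwise by less than $\psi(L)$.
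\end{corollary}

\begin{proof}
Let $U_k$ be the set of surfaces for which such geodesics exist for some $L\ge k$. It is open because length functions are continuous. It contains every surface with exponential multiplicities. These surfaces are dense, by Theorem~\ref{theo:main}(3) if $\dim\TT>0$, and by Corollary~\ref{cor:Q} for the thrice-punctured sphere. By Baire's theorem, $\bigcap_kU_k$ is dense.
\end{proof}

\begin{remark}
The exponent in Proposition~\ref{prop:rational} tends to $0$ as $A$ grows, so exponential growth does not pass to the closure of $\DD$ by our argument. We do not know whether the exceptional set in Theorem~\ref{theo:main}(2) is non-empty. Apart from Remark~\ref{rem:bounded}, we have proved no upper bound for the multiplicities.
\end{remark}

\end{document}
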